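# Computing the Hempel distance of a strongly irreducible Heegaard splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes max{d, 2} exactly, where d is the Hempel distance of a given Heegaard splitting. So the distance of every strongly irreducible splitting is computable, and the disjoint curve property is decidable. This answers a question of Birman.

## 1. Introduction

Let M = V ∪_Σ W be a Heegaard splitting of genus g ≥ 2 of a closed orientable 3-manifold. A *curve* is an isotopy class of essential simple closed curves in Σ. Let 𝒟 and ℰ be the sets of *meridians* (curves bounding discs) of V and W. The *Hempel distance* d is the distance from 𝒟 to ℰ in the curve graph [He]. The splitting is strongly irreducible when d ≥ 2. It has the disjoint curve property when d ≤ 2.

Birman asked for an algorithm to compute d [Bi, Problem 4]. She also asked whether, knowing that d ≥ 2, one can decide if d ≥ 3 [Bi, Problem 6].

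**Previous results.**

- The distance between two given curves is computable (Leasure; Shackleton [Sh]). Since 𝒟 and ℰ are infinite, this only certifies upper bounds on d.
- Masur and Schleimer [MS] compute d up to an additive error depending on g.
- There are sufficient conditions on a diagram for lower bounds on d, such as those of Lustig–Moriah [LM] and Berge [Be].
- Colding, Gabai and Ketover [CGK] decide whether d ≤ 1 when M is non-Haken and hyperbolic.

**New results.**

**Theorem 1.** There is an algorithm that, given a Heegaard diagram of any genus g ≥ 2, computes max{d, 2}.

This answers Birman's second question, and solves her first problem for all strongly irreducible splittings. We do not separate the values 0, 1 and 2 in general, and we give no bound on the running time.

The algorithm terminates because of the next theorem. For a measured lamination λ, put m_V(λ) = inf{i(λ,D) : D ∈ 𝒟}, and define m_W likewise.

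**Theorem 2.** We have d ≤ 2 if and only if some nonzero measured lamination λ has m_V(λ) = m_W(λ) = 0.

**Corollary 3.**

(a) The distance is computable for all genus two splittings, and for all splittings of non-Haken hyperbolic manifolds.

(b) If d ≥ 3, then for each K there are finitely many pairs (D,E) ∈ 𝒟×ℰ with i(D,E) ≤ K, and one can list them. One can also decide whether another given splitting is homeomorphic to this one.

**Method.** Kobayashi and Rieck [KR] control a strongly irreducible surface locally. They compress it maximally to both sides, using only the discs visible in one region. Strong irreducibility makes the resulting surfaces incompressible, and this is very restrictive (their Claims 6 and 7).

One step of our argument resembles this, with "visible in a region" replaced by "visible at a given scale along λ". If Theorem 2 failed, discs of both V and W would be visible over arbitrarily long ranges of scales (§4). Compressing along the visible discs would then give a splitting of an acylindrical manifold with infinitely many symmetries (§3). That is impossible (§2). Section 5 gives the algorithm.

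Call a curve *V-small* if it has zero intersection number with some meridian of V. Thus d ≤ 2 exactly when some curve is both V-small and W-small. We use two standard facts.

**(S1)** A curve that meets a meridian of V once is V-small. The boundary of a neighbourhood of their union is a meridian.

**(S2)** Suppose a properly embedded annulus in V has essential boundary curves and is not boundary parallel. Then those curves are V-small. To see this, compress or boundary-compress the annulus, as in [KR, Step 2].

Throughout §§2–4 we assume d ≥ 3.

## 2. Symmetries

**Proposition 4.** The stabilizer of (𝒟,ℰ) in Mod(Σ) is finite.

This statement is not new. Johnson [Jo] proved it for d ≥ 4, and it is the main theorem of Zou's preprint [Z] for d ≥ 3. We include a proof. Like Johnson's, it uses a one-parameter family of Rubinstein–Scharlemann graphics [RS].

By [He] and geometrization, M is hyperbolic. Its mapping class group is therefore finite, by Mostow rigidity and [GMT]. So it suffices to prove:

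(†) If a diffeomorphism φ of M preserves V and W and is isotopic to the identity, then φ|Σ is homotopic to the identity of Σ.

### 2.1 Nested positions

A *position* is a pair of embeddings p, q: Σ → M, each isotopic to the inclusion. Let P and Q be their images, with corresponding sides V_P, W_P and V_Q, W_Q. We identify curves on P and Q with curves on Σ using p and q. Put

R = W_P ∩ V_Q, U = V_P ∩ W_Q, Ω = R ∪ U, P° = P ∩ W_Q, Q° = Q ∩ V_P.

Then P ∪ Q ⊂ Ω and R ∩ U = P ∩ Q. Call a subset of a surface *trivial* if all its loops are null-homotopic in the surface. A transverse position is *nested* if:

**(N1)** P° is trivial in P, and Q° is trivial in Q.

**(N2)** There is a map ρ: Ω → Σ with ρp ≃ id ≃ ρq.

Now consider a position whose tangencies are all of type A₁, A₂ or A₃. Around each tangency choose a small ball in which P and Q are graphs over a disc. In that ball P ∩ Q is a point, an arc, or four prongs meeting at a point. In the last case call the tangency a *vertex*. A tangency is *positive* if V_P and V_Q lie on the same side there, and *negative* otherwise.

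A *resolution* is a transverse position obtained by changing the graph Q inside these balls. Its *state* records how the prongs are paired at each vertex. Resolutions with the same state differ by isotopy and by births and deaths of small circles. A *switch* changes the state at one vertex.

At a vertex, P° has two opposite sectors. Say that the *P-band is on* if the resolution joins them, and similarly for Q. At a positive vertex the two bands are both on or both off. At a negative vertex exactly one is on. Up to small discs and holes, P° is a fixed surface together with the P-bands that are on. The same holds for Q°.

**Lemma 5.** Conditions (N1) and (N2) depend only on the state. A switch at a positive vertex preserves (N2). If any switch takes a nested state to a state satisfying (N1), then the new state is nested.

*Proof.* The claim about (N1) is clear.

Let B be a small ball in which P and Q are graphs. If ρ is null-homotopic on Ω ∩ B, then ρ extends over B. In that case (N2) survives any change of the graphs inside B, because p and q change only on discs and π₂(Σ) = 0.

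At a positive tangency, Ω ∩ B is the contractible region between the two graphs. Just before and just after the birth of a circle, the components of Ω ∩ B are simply connected. Since Σ is aspherical, this proves the first two assertions.

It remains to consider a switch at a negative vertex. Here Ω ∩ B consists of two half-balls glued along two arcs. It is homotopy equivalent to the boundary α ∪ β of the small bigon across which the switch pushes Q, where α ⊂ P and β ⊂ Q. One of these arcs lies in R and the other in U. We must arrange that ρ(α ∪ β) is null-homotopic.

Suppose both corners of the bigon lie on one component c of P ∩ Q. Close up α and β with the same subarc of c. The resulting loops are homotopic, in P and Q respectively, to an intersection curve of the new state. By (N1) for the new state, both are null-homotopic. Hence so is α ∪ β.

Suppose instead that the corners lie on different components c and c′. Since c is inessential in P, we may make ρ constant near c. Redefine ρ on the U side of c, so that it runs once around a chosen loop of Σ as one moves away from c. The loop α ∪ β passes through c exactly once, so a suitable choice makes its image null-homotopic. Since c is inessential in both P and Q, the maps ρp and ρq change only inside discs. ∎

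An *exit* is a switch from a nested state to a non-nested one. By Lemma 5 the new state violates (N1). An exit has *type 0* if its vertex is positive. At a negative vertex, it has *type 1* if it turns on the P-band and *type 2* if it turns on the Q-band.

When P° is trivial, filling its holes gives a union of disjoint discs. A band that makes P° nontrivial joins one of these discs to itself and creates an essential annulus. Call the core of this annulus the *exit curve*. It is the only essential curve in the new P°, and it is parallel to a component of the new P ∩ Q. The same applies to Q°. Closing up two such bands inside the discs shows:

(∗) Exit curves made by two bands on the same trivial subsurface meet at most once.

**Lemma 6.** A type 0 exit makes both P° and Q° nontrivial, with the same exit curve. The curve of a type 1 exit lies in 𝒟, and the corresponding component of P ∩ Q is inessential in Q. The curve of a type 2 exit lies in ℰ, and the corresponding component is inessential in P.

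*Proof.* After a type 0 exit (N2) still holds. So each component of P ∩ Q represents the same class on P as on Q.

After a type 1 exit Q° is still trivial, so every intersection curve is inessential in Q. The bigon of the switch lies in V_P ∩ V_Q. It gives a homotopy in V_P from the exit curve to a loop in the old Q°. Each component of the old Q° is a planar surface in V_P whose boundary curves are null-homotopic in P. So the exit curve is null-homotopic in V_P, and Dehn's lemma applies. Type 2 is symmetric. ∎

**Lemma 7.** Suppose a position has a type 0 exit with curve y. If it also has a type 1 exit, from any nested state, then y is V-small. If it also has a type 2 exit, then y is W-small.

*Proof.* We treat type 1. Let the type 0 exit be at the vertex v. Starting from its nested state, turn on the P-bands at the negative vertices one at a time. As long as the state stays nested, turning on v produces a P° containing y. So v remains an exit with curve y. If we meet a type 1 exit, then y is V-small by (∗), Lemma 6 and (S1).

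Otherwise the negative P-bands, all taken together, leave P° trivial. We show that then there is no type 1 exit at all. Suppose τ → τ′ is one. Turn off all positive vertices in τ and τ′ to obtain τ₀ and τ₀′. By Lemma 5, τ₀ is nested.

The state τ₀′ satisfies (N1): its P-bands are all negative, and its Q-bands are among those of τ. So τ₀′ is nested, and hence τ′ satisfies (N2), both by Lemma 5. But τ′ has an intersection curve that is essential in P and inessential in Q. This contradicts (N2). ∎

### 2.2 Proof of (†)

Let f: M → [0,1] be a standard sweepout. Its extreme levels are spines Γ_V and Γ_W. Their complement is Σ×(0,1), with Σ = Σ×{1/2}. We may assume that φ = (φ|Σ)×id on Σ×[1/20, 19/20].

Let φ_r be an isotopy from the identity to φ, and put h_r = f∘φ_r⁻¹. A triple z = (r,s,t) gives the position

p(x) = (x,s), q(x) = φ_r(x,t).

So P = f⁻¹(s) and Q = h_r⁻¹(t). Choose r₀ > 0 such that |h_r − f| < 1/10 for r ≤ r₀. This inequality also holds at r = 1. The perturbations below are small enough to preserve it.

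First perturb the isotopy so that, for r ≥ r₀, the function h_r is nonconstant on each of Γ_V and Γ_W, and f is nonconstant on each of φ_r(Γ_V) and φ_r(Γ_W). This is possible because having three chosen points on one level is a condition of codimension two.

Small meridians shrink to points of the spines. So by compactness there is ε < 1/10 such that, for r ≥ r₀:

(B) If s = ε, some meridian of V_P misses Q. If t = ε, some meridian of V_Q misses P. The same holds for W_P and W_Q when s = 1−ε or t = 1−ε respectively.

Let 𝔹 = [0,1]×[ε,1−ε]². Perturb again, preserving (B), to arrange two things.

- On the relevant part of Σ×(0,1), we have φ₀(x,t) = (x, t−k(x)). Here k is a small Morse function with distinct critical values, and 0 is the largest a for which {k ≥ a} is nontrivial.
- For z ∈ 𝔹, all tangencies have type A₁, A₂ or A₃. This follows from Thom transversality, since worse tangencies have codimension at least 5 in M×[0,1].

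Let G ⊂ 𝔹 be the set of points having a nested state. Let F_i ⊂ G be the set of points having an exit of type i. Add to F₁ the points of G with s = ε or t = ε. Add to F₂ the points of G with s = 1−ε or t = 1−ε.

If z′ is near z, every resolution of z′ is, up to isotopy, a resolution of z. Also an exit at z′ gives an exit of the same type at z. So G and the F_i are closed. If z ∈ G has no exit, then all its states are nested, and z is interior to G. So the frontier of G in 𝔹 lies in F₀ ∪ F₁ ∪ F₂.

We claim:

(C) If |h_r − f| < 1/10 and P ∩ Q ≠ ∅, then z ∉ F₁ ∩ F₂.

Indeed |s−t| < 1/10. If s ≤ 1/2, then s,t < 1−ε, and P ∪ Q lies in the handlebody {h_r ≤ 0.7}. By Lemma 6, a type 2 exit curve would be null-homotopic in this handlebody, and so would lie in 𝒟 ∩ ℰ. Thus z ∉ F₂. If s ≥ 1/2, the handlebody {f ≥ 0.3} shows in the same way that z ∉ F₁.

It follows that F₀ ∩ F₁ ∩ F₂ = ∅. For r ≤ r₀ this is (C). For r ≥ r₀, Lemma 7 and (B) would make a type 0 exit curve both V-small and W-small.

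Fix κ > 0 and put u_i(z) = min{κ, dist(z,F_i)}. Let Δ be the 2-simplex. Define Φ: 𝔹 → Δ/∂Δ ≅ S² to be [u₀:u₁:u₂] on G and the base point elsewhere. This map is continuous, and it sends the boundary of each square {r = const} to the base point. So its degree on these squares does not depend on r.

At r = 0, condition (N2) always holds, by projecting to Σ. So G meets this square in the triangle t ≥ s. The three sides of the triangle lie in F₀, F₁ and F₂ respectively. Hence the degree is ±1.

Therefore F₁ ∩ F₂ contains a point with r = 1. Otherwise, for small κ, we would have u₀ ≤ κ = max(u₁,u₂) on that whole square, and Φ would not be surjective there.

At this point P ∩ Q = ∅, by (C). So there are no exits, and (s,t) is (ε,1−ε) or (1−ε,ε). The second choice violates (N1). For the first, p is homotopic in Ω to the inclusion of Σ, and q is homotopic in Ω to φ|Σ, in each case through level surfaces. Applying ρ gives φ|Σ ≃ id. This proves (†) and Proposition 4. ∎

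## 3. Compressing along the visible discs

Give sets of curves the topology of pointwise convergence, which is compact and metrizable. Let 𝔛 be the closure of the Mod(Σ)-orbit of (𝒟,ℰ). A point (𝒜,ℬ) of 𝔛 records the discs that remain visible along a sequence of changes of marking. Related limits of meridian sets appear in [BJM].

**Lemma 8.** Let (𝒜,ℬ) ∈ 𝔛. Compress Σ along any maximal system of disjoint curves in 𝒜, and cap off spheres with balls. Then 𝒜 is the meridian set of the resulting compression body C. The same holds for ℬ.

*Proof.* Write 𝒜 = lim 𝒟_n, where 𝒟_n is the meridian set of a handlebody V_n. For large n the system lies in 𝒟_n, and then so do all meridians of C. So they lie in 𝒜.

Conversely, let a ∈ 𝒜. We induct on its intersection number with the system. If this is zero, a belongs to the system by maximality.

Otherwise, in V_n, surger the disc of a along an arc of intersection that is outermost in a disc of the system. This writes a as a product of two simple loops that are null-homotopic in V_n and meet the system fewer times. Only finitely many pairs of loops can arise in this way, so one pair occurs for infinitely many n. Each of its loops is inessential or lies in 𝒜. By induction both are null-homotopic in C. So a is null-homotopic in C, and is a meridian of C. ∎

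Define the *complexity* of (𝒜,ℬ) to be the largest number of disjoint curves in 𝒜 plus the same number for ℬ. Lemma 8 has two consequences.

(i) If ξ_n → ξ in 𝔛, then ξ ⊂ ξ_n in both coordinates for large n.

(ii) If ξ′ ⊂ ξ in 𝔛 and their complexities are equal, then ξ′ = ξ.

**Lemma 9.** If (𝒜,ℬ) ∈ 𝔛 and both sets are nonempty, then its stabilizer is finite.

*Proof.* By (i) we may translate so that 𝒜 ⊂ 𝒟 and ℬ ⊂ ℰ. The two compression bodies then embed as C ⊂ V and C′ ⊂ W. They form a Heegaard splitting of N = C ∪ C′ of distance at least 3. If N = M, apply Proposition 4.

Otherwise ∂N ≠ ∅. By [Sc, Theorem 3.1], a connected essential surface F in a compact orientable 3-manifold bounds the distance of every splitting by 2 − χ(F). So N has no essential sphere, disc, annulus or torus. By Johannson's theorem [Jh, §27], its mapping class group is finite.

Every element of the stabilizer extends over C and C′. So the elements of some finite-index subgroup have extensions that are isotopic to the identity on ∂N. These extend further over M, preserving V and W. By Proposition 4 this subgroup is finite. ∎

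**Proposition 10.** For each K there is N(K) with the following property. Let (D_k,E_k) be a sequence in 𝒟×ℰ such that, for every k, all intersection numbers among D_k, E_k, D_{k+1}, E_{k+1} are at most K. Then the sequence takes at most N(K) values.

*Proof.* Let 𝒫 be the graph whose vertices are the ordered filling pairs of curves with intersection number at most K. Join two pairs when all intersection numbers among their four curves are at most K. This graph is locally finite and has finitely many Mod(Σ)-orbits of vertices.

For ξ = (𝒜,ℬ) ∈ 𝔛, let 𝒫_ξ be the subgraph spanned by the vertices in 𝒜×ℬ. Every pair in 𝒟×ℰ fills, since d ≥ 3. So we must bound the size of the components of 𝒫_{(𝒟,ℰ)}.

Suppose there is no bound. Translate larger and larger connected subgraphs so that they contain one fixed vertex, and pass to a limit. By local finiteness we obtain ξ ∈ 𝔛 for which 𝒫_ξ has an infinite component. Choose such a ξ of least complexity.

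That component contains distinct vertices w_n in a single orbit, say γ_n w_n = w. Pass to a subsequence with γ_nξ → ξ′. Then w lies in an infinite component of 𝒫_{ξ′}. By (i), minimality and (ii), we have γ_nξ = ξ′ for all large n. The γ_n are distinct, so ξ has infinite stabilizer. This contradicts Lemma 9. ∎

## 4. Proof of Theorem 2

A *subsurface* is connected, essential, and not a pair of pants. It may be Σ or an annulus. A *curve in Z* is a non-peripheral curve, or the core if Z is an annulus. We write 𝒞(Z) for the curve graph, π_Z for subsurface projection, and d_Z for projection distance. *Markings* are complete clean markings [MM2]. The *support* of a minimal lamination is the subsurface it fills, which is an annulus for a closed curve. A *hole* for V is a subsurface cut by every meridian of V.

We use the following results. Their constants depend only on g.

**(P1)** [MM1, MM2] The graph 𝒞(Z) is Gromov hyperbolic. If X ⊊ Z and every vertex of a geodesic in 𝒞(Z) cuts X, then the geodesic has bounded projection to X.

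**(P2)** [MM2; see also BHS] Any two markings of Z are joined by a sequence of elementary moves whose projection to each X ⊂ Z stays boundedly close to a geodesic between the projections of its endpoints.

**(P3)** [Kl] Let ν be a minimal lamination filling a non-annular X. Let c_n be geodesic curves or arc systems in X, no Hausdorff accumulation point of which crosses ν. Then π_X(c_n) converges to the point ν of ∂𝒞(X).

**(P4)** [MS, Theorem 1.1 and §11] There is a constant N₀ with the following property. Let Z be a hole for V with diam π_Z(𝒟) ≥ N₀. Then Z is not an annulus. If Z contains a meridian, every meridian is at bounded d_Z-distance from one contained in Z. If Z contains no meridian, it is a horizontal boundary component of an I-bundle in V whose horizontal boundary lies in Σ.

Call Z *wide* for V if it is not a hole for V, or if diam π_Z(𝒟) ≥ N₀.

**Lemma 11.**

(a) If Z is wide for V, then some curve in Z is V-small. This does not use d ≥ 3.

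(b) Let Z ≠ Σ be wide for both V and W. Then Z is a non-annular hole for both. Moreover, either Z contains a meridian of V, or Σ − Z has an annular component whose core y_V is not V-small. The same holds for W.

*Proof.* By (P4), a subsurface that is wide for V is of one of three kinds.

1. Z is not a hole, or is one end of a product I-bundle. Then every curve in Z is V-small. In the product case, apply (S2) to the vertical annulus over the curve.
2. Z is a hole containing a meridian. Then that meridian and all components of ∂Z are V-small.
3. Z is a hole containing no meridian, and is the horizontal boundary of a twisted I-bundle. Then the boundary of a vertical Möbius band is V-small, by (S2) applied to the frontier of a neighbourhood of the band.

This proves (a). In (b), the first kind cannot occur for either handlebody, by (a) and d ≥ 3. So Z is a non-annular hole for both.

Suppose Z is of the third kind for V. By (S2), a component of ∂Z that is not V-small lies on a boundary-parallel vertical annulus. So it bounds an annular component of Σ − Z, as required. It remains to rule out that all components of ∂Z are V-small.

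In that case none of them is W-small. So Z is of the third kind for W, and all the vertical annuli in W are boundary parallel. Thus W is itself a twisted I-bundle, with vertical boundary Σ − Z. This is a single annulus, since otherwise a vertical meridian disc with both ends on one annulus would miss another. The core of this annulus is V-small, so Z contains a meridian of V. This is a contradiction. ∎

The next lemma finds a disc visible at a given scale. It uses nested disc surgery, as in [MM3].

**Lemma 12.** For each K there are L and L′ with the following property. Let μ be a marking of a non-annular Z, and let D⁻, D⁺ ∈ 𝒟 cut Z. Suppose that:

- μ lies within K of a geodesic from π_Z(D⁻) to π_Z(D⁺);
- d_Z(μ,D^±) ≥ L′;
- d_X(μ,D^±) ≤ K for every X ⊊ Z with d_Z(μ,∂X) ≤ L′.

Then some meridian of V has a representative that crosses ∂Z at most four times and crosses μ at most L times. If D⁻ and D⁺ lie in Z, so does this meridian.

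*Proof.* There are finitely many pairs (Z,μ) up to homeomorphism. Fix a hyperbolic metric with geodesic boundary for each, with equal boundary lengths. Extend it over Σ and make D^± geodesic. Let Z₀ be Z minus thin boundary collars. Then simple geodesics meet Z₀ in the same essential arcs and curves as they meet Z.

*Claim.* For suitable L₀ and L′, every segment of length L₀ in D⁻ ∩ Z₀ meets every segment of length L₀ in D⁺ ∩ Z₀.

Otherwise take counterexamples D_n^± with L₀ = L′ = n and with (Z,μ) fixed. The disjoint segments subconverge to complete simple geodesics in Z₀ that do not cross. Their closures contain minimal laminations ν⁻ and ν⁺ that do not cross.

Let X be the support of ν⁺. The D_n⁺ are simple and accumulate on ν⁺, so d_X(μ,D_n⁺) → ∞. This follows from (P3), or from unbounded spiralling if ν⁺ is closed. The third hypothesis then forces X = Z. Likewise ν⁻ fills Z, and hence ν⁻ = ν⁺. By (P3), both sequences π_Z(D_n^±) converge to the same boundary point. This contradicts the first hypothesis and proves the claim.

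Increase L′ so that every component of D^± ∩ Z₀ is longer than L₀. Call a subarc of D^± *long* if its interior contains a segment of length L₀ lying in Z₀, and *short* otherwise. A short arc contains no whole component of D^± ∩ Z₀. So it crosses ∂Z₀ at most twice, and has length at most 2L₀ in Z₀.

Let Δ^± ⊂ V be transverse discs bounded by D^±. Call their arcs of intersection *chords*. A chord outermost in Δ⁺ cuts off an arc a ⊂ D⁺ whose interior misses D⁻. By the claim, a is short. Let J be an arc of D⁻ with the same endpoints.

Suppose J is long. Then some chord has an endpoint in the interior of J, and every such chord has both endpoints there. Among these chords choose one outermost in Δ⁺. It cuts off an arc a′ ⊂ D⁺ whose interior misses the interior of J. By the claim, a′ is short. Replace a by a′, and replace J by its subarc between the endpoints of a′.

After finitely many steps both J and a are short. The loop J ∪ a is simple. It is null-homotopic in V, since both arcs are homotopic to the chord. It is essential in Σ, since geodesics form no bigons. So it is the required meridian. ∎

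Fix D₀ ∈ 𝒟 and E₀ ∈ ℰ, and let b = D₀ ∪ E₀. This set fills Σ, and its projections to all subsurfaces have uniformly bounded diameter. For D ∈ 𝒟 and E ∈ ℰ that both cut Z, define the *overlap*

ω_Z(D,E) = ½ (d_Z(b,D) + d_Z(b,E) − d_Z(D,E)).

**Proposition 13.** The overlaps ω_Z(D,E) are bounded above, uniformly in Z, D and E.

*Proof.* We induct on the complexity of Z. If T = ω_Z(D,E) is large, then Z is wide for both handlebodies. By Lemma 11(b), Z is not an annulus, which starts the induction.

Now suppose that overlaps are bounded in all subsurfaces of lower complexity. Below, O(1) denotes a bound independent of Z, D, E and T. Assume that T is large. Then Z is a hole for both handlebodies.

Put D⁻ = D₀, D⁺ = D, E⁻ = E₀ and E⁺ = E. If Z contains a meridian of V, use (P4) to replace D^± by meridians in Z at bounded d_Z-distance. Do the same for W.

Take a geodesic from π_Z(D⁻) to π_Z(D⁺). Let I be the part of it at distance between T/3 and 2T/3 from the start. By hyperbolicity, I lies within O(1) of a geodesic from π_Z(E⁻) to π_Z(E⁺). Also, any geodesic from π_Z(D⁺) to π_Z(E⁺) stays at least T − O(1) from the start.

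Choose markings μ^± of Z containing a curve of π_Z(D^±). Join them by a sequence μ_k as in (P2).

Consider X ⊊ Z with ∂X within T/4 of I. By (P1), the projections to X of b, D⁻, E⁻ and μ⁻ agree up to O(1). So do those of D⁺, E⁺ and μ⁺. By induction,

d_X(b,D⁺) ≤ ω_X(D⁺,E⁺) + O(1) = O(1).

So all seven projections agree up to O(1). By (P2), so do the projections of all the μ_k.

There is a run of consecutive indices k for which π_Z(μ_k) stays within O(1) of I and travels a distance T/3 − O(1). For T large, Lemma 12 applies at each of these markings, to V and to W, with constants independent of T. It gives D_k ∈ 𝒟 and E_k ∈ ℰ. These cross μ_k only O(1) times, and hence also cross μ_{k−1} and μ_{k+1} only O(1) times.

We claim that all intersection numbers among D_k, E_k, D_{k+1}, E_{k+1} are O(1).

If Z contains a meridian of V, then D_k ⊂ Z. Otherwise D_k crosses the curve y_V of Lemma 11 at least twice, by (S1). This uses all four of its crossings with ∂Z. So D_k lies in the union of Z and the annulus around y_V. That annulus is a hole for V, so d_{y_V}(b,D_k) = O(1) by (P4). The same statements hold for E_k and y_W.

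Up to homeomorphism of Σ there are finitely many pairs (Z,μ_k). For each, our four curves lie in a finite list, up to powers of the Dehn twists about y_V and y_W. If two of the curves cross the same one of these annuli, their relative twisting there is O(1), by the previous paragraph. If only one of the two crosses it, the twisting does not affect their intersection number. This proves the claim.

By Proposition 10, the D_k take O(1) values. But d_Z(D_k,μ_k) = O(1), and the μ_k travel a distance T/3 − O(1) in bounded steps. Hence T = O(1). ∎

We need one more observation, which holds for any d.

(W) If λ is minimal and m_V(λ) = 0, then its support Y is wide for V.

If λ is a closed curve, some meridian misses it. Otherwise suppose Y is a hole, and choose D_n ∈ 𝒟 with i(λ,D_n) → 0. No accumulation point of the D_n crosses λ. So π_Y(D_n) → λ by (P3), and π_Y(𝒟) is unbounded.

**Proof of Theorem 2.** If d ≤ 2, take λ to be a curve that is both V-small and W-small.

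Conversely, suppose that m_V(λ) = m_W(λ) = 0 and d ≥ 3. Pass to a minimal component of λ, with support Y. By (W) and Lemma 11(b), Y is a non-annular hole for both handlebodies, possibly Σ itself.

Choose D_n ∈ 𝒟 and E_n ∈ ℰ whose intersection numbers with λ tend to 0. By (P3), their projections converge to the same point of ∂𝒞(Y). So ω_Y(D_n,E_n) → ∞, contradicting Proposition 13. ∎

## 5. The algorithm

We now drop the assumption d ≥ 3. None of the constants of §§2–4 will need to be computed.

Write Σ = ℍ²/Π, where Π is an explicit Fuchsian group with real algebraic entries. Represent curves by geodesics. A *cut system* **v** for V is a set of g disjoint meridians that cuts Σ into a connected planar surface S.

A set of arcs in S has a *Whitehead graph*. Its vertices are the 2g boundary circles of S, and each arc joining two different circles gives an edge. Say that the arcs *block* **v** if this graph is connected and stays connected when any one vertex is deleted. The next lemma is a version of the Whitehead criterion (compare Otal [Ot]).

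**Lemma 14.**

(a) If some arcs of a geodesic block **v**, then every meridian of V crosses the geodesic at a point of one of these closed arcs.

(b) If λ is a minimal measured lamination with m_V(λ) > 0, then finitely many arcs of λ block some cut system for V.

*Proof.* (a) Each component of **v** contains an endpoint of one of the arcs. Any other meridian disjoint from **v** separates the boundary circles of S, so it crosses one of the arcs.

If a meridian meets **v**, an outermost arc argument gives a subarc of it that is essential in S and has both ends on one circle v. This subarc separates the remaining circles. The graph minus v is connected, so the subarc crosses one of the arcs.

(b) Let m = m_V(λ). Choose **v** so that i(λ,**v**) exceeds its infimum over all cut systems by less than m. The arcs of λ ∩ S fall into finitely many parallel families. Their graph is connected. Otherwise a boundary curve of a neighbourhood of one component would be a meridian missing λ.

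Suppose that deleting v disconnects the graph. Take a neighbourhood of the circles of one remaining component, together with all the arcs touching them. Some component of its frontier separates these circles from another circle different from v. This frontier component misses λ, so it is not a closed curve. Hence it is an arc with both ends on v.

Surgery along this arc gives meridians v′ and v″ with i(λ,v′) + i(λ,v″) ≤ i(λ,v). One of them separates the two copies of v in S. Substituting it for v gives a cut system whose intersection number with λ is smaller by at least m. This contradicts the choice of **v**. ∎

Let B₁ ⊂ B₂ ⊂ ⋯ be concentric open balls that exhaust ℍ² and are defined by algebraic data, with B₁ projecting onto Σ. Let 𝒢 be the space of geodesics meeting the closure of B₁. In endpoint coordinates, 𝒢 is compact and semialgebraic. Enumerate the elements of Π, the cut systems for V, and the cut systems for W.

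Fix n ≥ 2. Let O_j ⊂ 𝒢^{n−1} be the set of tuples (ℓ₁,…,ℓ_{n−1}) satisfying at least one of these conditions.

1. For some i, and some a among the first j elements of Π, the geodesic ℓ_i crosses aℓ_i or aℓ_{i+1} transversely.
2. For one of the first j cut systems **v** for V, the arcs of ℓ₁ that lie in B_j and join consecutive lifts of **v** project to arcs that block **v**.
3. The same holds for ℓ_{n−1} and one of the first j cut systems for W.

The sets O_j are open and increasing. Each is defined by finitely many conditions on crossings with explicit geodesics, or between translates of the ℓ_i. So each is semialgebraic, with a computable description. By Tarski's decision procedure, we can test whether O_j = 𝒢^{n−1}.

**Proposition 15.** We have d > n if and only if O_j = 𝒢^{n−1} for some j.

*Proof.* Suppose d ≤ n. Take a path c₀,…,c_n from 𝒟 to ℰ, allowing repetitions. Lifts of c₁,…,c_{n−1} give a tuple that never satisfies condition 1. By Lemma 14(a), it never satisfies condition 2 or 3.

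Conversely, suppose no O_j is the whole space. By compactness, some tuple lies in no O_j. Its entries project to simple geodesics in Σ, and consecutive ones do not cross. Choose a minimal lamination λ_i in the closure of the i-th geodesic, and give it a transverse measure. Consecutive λ_i are equal or disjoint as geodesic laminations.

Any finite set of arcs of λ₁ is approximated by arcs of the first geodesic. Since condition 2 always fails, Lemma 14(b) gives m_V(λ₁) = 0, for every choice of measure. Likewise m_W(λ_{n−1}) = 0.

If all the λ_i are equal, Theorem 2 gives d ≤ 2 ≤ n.

Otherwise delete consecutive repetitions. This leaves a sequence of between 2 and n−1 laminations in which consecutive supports can be made disjoint. Choose a curve in the support of each term. By (W) and Lemma 11(a), we may take the first curve V-small and the last curve W-small. Adding a meridian at each end gives a path of length at most n from 𝒟 to ℰ. ∎

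**Proof of Theorem 1.** For n = 2, 3, … run two searches in parallel. The first enumerates sequences of curves, looking for a path of length at most n from 𝒟 to ℰ. Whether a curve is a meridian is a word problem in a free group. The second tests O_j = 𝒢^{n−1} for j = 1, 2, ….

By Proposition 15, exactly one search halts for each n. The first n for which a path is found is max{d,2}. ∎

**Proof of Corollary 3.** (a) In both classes a weakly reducible splitting is reducible [CG], so d ≠ 1. It therefore suffices to decide reducibility. For non-Haken hyperbolic manifolds this is done in [CGK]. By theorems of Haken, Waldhausen and Bonahon–Otal, a genus two splitting is reducible exactly when M is reducible, is S³, or is a lens space. These conditions are decidable [Ma].

(b) Take n = 2 and find j with O_j = 𝒢. Put L = 2 diam(B_j) + 1. A lift in 𝒢 of any D ∈ 𝒟 satisfies neither condition 1 nor condition 2, so it satisfies condition 3. By Lemma 14(a), every segment of D of length L then crosses every E ∈ ℰ. Hence

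length(D) ≤ L·(i(D,E) + 1),

and the same bound holds for E. So the pairs with i(D,E) ≤ K can be listed.

Given another splitting, first check that it has the same genus and distance at least 3. Choose a pair of its meridians (D′,E′), one from each side. A homeomorphism of splittings must take this pair, in one order or the other, to a pair on the list for K = i(D′,E′). Only finitely many mapping classes take one filling pair to another, and they can be enumerated. For each, test whether it takes cut systems for the two handlebodies to meridians. ∎
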